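\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pn}{\mathcal{P}_n}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The probability that a random real plane curve is maximal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A nonsingular real plane curve of degree $n$ is maximal if its real locus has $\frac12(n-1)(n-2)+1$ components. We prove that the probability that a random curve is maximal lies between $e^{-Cn^4}$ and $e^{-cn^4}$. This holds for a large family of ensembles with i.i.d.\ coefficients, among them the Kostlan, Kac and real Fubini--Study ensembles. As a by-product, we show that the spectral gap of a random complex plane curve is bounded below independently of the degree.
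\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the topology of random real algebraic curves of high degree in the projective plane. By Harnack's theorem \cite{Har}, the real locus of a nonsingular curve of degree $n$ has at most $g_n+1$ connected components, where $g_n=\frac12(n-1)(n-2)$ is the genus. Curves attaining this bound are called \emph{maximal}. Their classification is the subject of the first part of Hilbert's sixteenth problem. We ask how much of the space of all curves they occupy. Our main result (Theorem \ref{main}) is that the logarithm of the probability of being maximal has exact order $-n^4$, for every ensemble in a large class.

Gayet and Welschinger \cite{GW} proved that for the Kostlan ensemble, and for its analogues on real projective surfaces, this probability is $O(e^{-cn})$. Their estimate also covers curves that miss Harnack's bound by $O(n)$ components. They observed that such curves have small genus away from the real locus, and then used the theory of laminar currents. Diatta and Lerario \cite{DL} and Ancona \cite{An} obtained rarefaction theorems for hypersurfaces of any dimension, by approximating a random polynomial with one of lower degree. These upper bounds, the best ones known to us, are at most exponentially small in $n$, and they leave the true order of decay open.

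A natural guess for the exponent is $n^3$. This is the speed of large deviations for the zero current of a Gaussian polynomial on the plane \cite{SZZ}. Moreover, a curve has a fixed proportion $1-\epsilon$ of the maximal number of components with probability at least $e^{-Cn^3}$ (Remark \ref{cheb}). Theorem \ref{main} shows that exact maximality is far less likely.

Our method has parallels with Bayraktar's proof \cite{Bay} that the limit distribution of zeros of random holomorphic sections does not depend on the law of the coefficients. That proof uses a change of variables, due to Bloom and Levenberg \cite{BL}, in which the value of the section at a point becomes a coordinate. This gives a small ball estimate depending only on a bound for the density. The Poincar\'e--Lelong formula and an integration by parts then turn estimates on the section into estimates on its zero set. We perform a change of variables at about $n^2$ points at once, and we let the points move with the polynomial. We then apply the Poincar\'e--Lelong formula to the test form $dh\wedge d^ch$, where $h$ is harmonic.

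\subsection{The setting}
Let $X=\C\mathbb{P}^2$, and let $\Pn$ be the space of real homogeneous polynomials of degree $n$ in $z_0,z_1,z_2$. Its dimension is $d_n=\binom{n+2}{2}$. If $F$ is a homogeneous polynomial and $x\in X$ is represented by a unit vector $z\in\C^3$, we write
$$|F|(x):=|F(z)|,\qquad |\nabla F|(x):=|\nabla F(z)|,\qquad \|F\|:=\max_X|F|.$$
We denote the zero set of $F$ in $X$ by $Z_F$, and call $F$ \emph{nonsingular} if $\nabla F$ does not vanish on $Z_F$. Almost every $f\in\Pn$ is nonsingular. For such $f$, let $b_0(f)$ be the number of components of $Z_f\cap\R\mathbb{P}^2$, and define the \emph{deficiency}
$$\delta(f):=g_n+1-b_0(f)\geq0.$$

Fix a constant $A>1$. For each $n$ let $S^n_1,\dots,S^n_{d_n}$ be a basis of $\Pn$ such that
\begin{equation}\label{h0}
A^{-n}|a|\leq\Big\|\sum_{j}a_jS^n_j\Big\|\leq A^n|a|\qquad\text{for all } a\in\R^{d_n}.
\end{equation}
Our random polynomial is $f_n=\sum_ja_jS_j^n$, where the $a_j$ are i.i.d.\ real random variables with a density $\phi$. We assume
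\begin{equation}\label{h1}
\phi\leq A,\qquad \Prob\{\log|a_1|>t\}\leq Ae^{-t^4}\quad\text{for } t\geq0.
\end{equation}
For lower bounds we also assume
\begin{equation}\label{h2}
\phi\geq 1/A\quad\text{on }[-1/A,1/A].
\end{equation}
Centered Gaussian and centered uniform laws satisfy these conditions for a suitable $A$.

\begin{thm}\label{main}
Assume \eqref{h0}, \eqref{h1} and \eqref{h2}. There are positive constants $c,C,n_0$, depending only on $A$, such that for $n\geq n_0$
$$e^{-Cn^4}\leq\Prob\{f_n\text{ is maximal}\}\leq e^{-cn^4}.$$
Moreover, for $0\leq\delta\leq cn$,
\begin{equation}\label{def}
\Prob\{\delta(f_n)\leq\delta\}\leq\exp\Big(-\frac{cn^4}{1+\delta}\Big).
\end{equation}
The upper bounds do not require \eqref{h2}.
\end{thm}

The upper bound is proved in three steps. Call $f$ \emph{$R$-tame} if, on $Z_f$, the gradient of $f$ is bounded below by $e^{-R}$ times some polynomial of degree at most $n/4$ (Definition \ref{tame}). First, for $R\geq Cn$, the probability of not being $R$-tame is roughly at most $e^{-cn^2R}$ (Theorem \ref{prob}). Second, an $R$-tame complex curve satisfies a Poincar\'e inequality with constant $CR/n^2$ (Theorem \ref{poin}). Third, a maximal curve is the double of a planar domain, so Hersch's argument \cite{Her} shows that its Poincar\'e constant cannot be small. Hence a maximal curve is not $cn^2$-tame. The lower bound comes from a quantitative patchworking construction.

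Theorem \ref{main} gives the exact order for every bounded deficiency. We do not know whether \eqref{def} is sharp when $\delta\to\infty$, nor whether $n^{-4}\log\Prob\{f_n\text{ is maximal}\}$ converges.

\subsection{Condition number and spectral gap}
The second step is deterministic and applies to complex polynomials. For nonsingular $f$ put $\kappa(f):=\|f\|/\min_{Z_f}|\nabla f|$. Let $\lambda_1(Z_f)$ be the first positive eigenvalue of the Laplacian on $Z_f$ for the metric induced by the Fubini--Study metric. For random complex curves, Ancona and Gayet \cite{AG} proved a lower bound on $\lambda_1$ that is a negative power of $n$. We obtain a uniform one.

\begin{thm}\label{gap}
There are absolute positive constants $c,n_0$ such that the following hold for $n\geq n_0$.
\begin{enumerate}
\item Every maximal $f\in\Pn$ satisfies $\kappa(f)\geq e^{cn^2}$.
\item Every nonsingular complex $f$ of degree $n$ satisfies $\lambda_1(Z_f)\geq cn/(n+\log^+\kappa(f))$.
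\item If $f=\sum_{|J|=n}a_J\binom{n}{J}^{1/2}z^J$ with i.i.d.\ standard complex Gaussians $a_J$, then $\lambda_1(Z_f)\geq c$ with probability at least $1-e^{-n}$.
\end{enumerate}
\end{thm}

\subsection{Examples}
The following bases satisfy \eqref{h0}.

\begin{example}[Kostlan ensemble]
Take the weighted monomials $\binom nJ^{1/2}z^J$, $|J|=n$. With Gaussian coefficients, this is the plane case of \cite{GW}. Condition \eqref{h0} follows from \eqref{norms} below, since $1\leq\binom nJ\leq3^n$.
\end{example}

\begin{example}[Kac ensemble]
Take the monomials $z^J$. With uniform coefficients, Theorem \ref{main} estimates the volume of the set of maximal polynomials in the cube $[-1,1]^{d_n}$.
\end{example}

\begin{example}[Orthogonal ensembles]
As in \cite{Bay}, let $K\subset X$ be a non-pluripolar compact set, $q$ a continuous weight and $\tau$ a Bernstein--Markov measure on $K$. Suppose that all three are invariant under complex conjugation, and take any orthonormal basis of $\Pn$ in $L^2(e^{-2nq}\tau)$. The left inequality in \eqref{h0} is immediate. The right one follows from the Bernstein--Markov inequality and the boundedness of the extremal function $V_{K,q}$. The choice $K=\R\mathbb{P}^2$, $q=0$, with the uniform measure, gives the real Fubini--Study ensemble of \cite{LL}.
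\end{example}

\section{Preliminaries}
The letters $c,C$ denote positive constants that may change from line to line. They depend on $A$ in statements about $f_n$ and are absolute otherwise. The degree $n$ is always assumed large.

\subsection{Norms and tame polynomials}\label{cauchy}
For a complex homogeneous polynomial $F$ of degree $j$, let $|F|_2$ be the Euclidean norm of its vector of monomial coefficients. The Cauchy--Schwarz inequality, and Parseval's identity on the torus $|z_0|=|z_1|=|z_2|=3^{-1/2}$, give
\begin{equation}\label{norms}
3^{-j/2}|F|_2\leq\|F\|\leq|F|_2.
\end{equation}
If $j\leq n$ and $\|F\|=1$, then $|F(z)|\leq e^2$ for $|z|\leq1+2/n$. By Cauchy's estimates, the first and second derivatives of $F$ are bounded by $Cn$ and $Cn^2$ on $|z|\leq1+1/n$. In particular, $|F|$ and $|\nabla F|$ are Lipschitz on $X$ with constants $Cn$ and $Cn^2$. Distances on $X$ refer to the Fubini--Study metric, normalized to be Euclidean at the origin of a standard affine chart.

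\begin{defn}\label{tame}
A complex homogeneous polynomial $f$ of degree $n$ is \emph{$R$-tame} if it is nonsingular and there is a homogeneous polynomial $Q$ of degree at most $n/4$, with $\|Q\|=1$, such that
$$|Q|\leq e^R\,\frac{|\nabla f|}{\|f\|}\qquad\text{on }Z_f.$$
\end{defn}

With $Q=1$ this says that $\kappa(f)\leq e^R$, which can fail because of a single point of the curve. A general $Q$ can be made to vanish at $cn^2$ prescribed points. This is why the failure of tameness is so unlikely.

\subsection{Currents and Green's formula}
We write $d^c=\frac{i}{2\pi}(\bar\partial-\partial)$. Let $\omega$ be the Fubini--Study form with $\int_X\omega^2=1$. For $F$ of degree $j$, the Poincar\'e--Lelong formula reads $dd^c\log|F|=[Z_F]-j\omega$. A function $h$ is harmonic when $dd^ch\wedge\omega=0$. Since the Green function of $X$ is bounded on one side, every continuous or quasi-plurisubharmonic function $v$ on $X$ satisfies
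\begin{equation}\label{submean}
dd^cv\wedge\omega\geq-\omega^2\quad\Longrightarrow\quad\sup_Xv\leq\int_Xv\,\omega^2+C.
\end{equation}
If $\Omega\subset X$ is an open set with smooth boundary, and the function $\psi$ and the $(1,1)$-form $\beta$ are smooth on $\overline\Omega$, then Stokes' theorem gives \cite[Ch.~III, \S3]{Dem}
\begin{equation}\label{green}
\int_\Omega(\psi\,dd^c\beta-dd^c\psi\wedge\beta)=\int_{\partial\Omega}(\psi\,d^c\beta-d^c\psi\wedge\beta).
\end{equation}

Let $J$ be the complex structure. For a real function $h$ and a tangent vector $e$,
\begin{equation}\label{tang}
(dh\wedge d^ch)(e,Je)=\tfrac1{2\pi}\big(dh(e)^2+dh(Je)^2\big).
\end{equation}
Suppose that $S=\{\psi=0\}$ is a regular level set, oriented as the boundary of $\{\psi\leq0\}$. Let $e\neq0$ lie in its complex tangent line $\ker\partial\psi$. Then $(J\nabla\psi,e,Je)$ is a positive basis of the tangent space of $S$. For every $2$-form $\beta$,
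\begin{equation}\label{bdry}
(d^c\psi\wedge\beta)(J\nabla\psi,e,Je)=\tfrac1{2\pi}|\nabla\psi|^2\,\beta(e,Je).
\end{equation}
By \eqref{tang} and \eqref{bdry}, the restriction of $d^c\psi\wedge dh\wedge d^ch$ to $S$ depends on $h$ only through $h|_S$.

\subsection{Real curves and maps to the sphere}
For a real Lipschitz function $u$ on a compact Riemann surface $Z$, let
$$\E(u):=\int_Zdu\wedge d^cu=\frac1{2\pi}\int_Z|\nabla u|^2\,d\mathrm{Area}.$$
The next lemma is a version of the arguments of Hersch \cite{Her}, Yang and Yau \cite{YY}, and Li and Yau \cite{LY}. It is the only place where the deficiency enters the upper bound.

\begin{lem}\label{hersch}
Let $f\in\Pn$ be nonsingular, and let $\mu$ be a probability measure on $Z_f$ without atoms. There are real Lipschitz functions $u_1,u_2,u_3$ on $Z_f$ with
$$\sum_j\Var_\mu(u_j)=1,\qquad\sum_j\E(u_j)\leq16\,(1+\delta(f)).$$
\end{lem}

\begin{proof}
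Write $\delta=\delta(f)$, and let $\iota$ be complex conjugation on $Z_f$. Each real component has a neighborhood biholomorphic to an annulus $\{1/r<|w|<r\}$ on which $\iota(w)=1/\bar w$. Remove the real component. Glue the disc $\{|w|<r\}$ along the outer half of the annulus, and glue the disc $\{1/r<|w|\leq\infty\}$ along the inner half.

Doing this for all real components gives a compact Riemann surface $Y$ of Euler characteristic $2-2g_n+2b_0(f)=4-2\delta$. The map $\iota$ extends to an antiholomorphic involution of $Y$ without fixed points, and the quotient is connected. So either $Y$ is connected of genus $\delta-1$, or it has two components of genus $\delta/2$ which are exchanged by $\iota$.

By the Riemann--Roch theorem, there is a meromorphic function $\varphi_0$ on $Y$ with exactly one pole, of order at most $\delta+1$. (Take $\varphi_0=0$ on the other component, if there is one.) The meromorphic function $\varphi=\varphi_0+\overline{\varphi_0\circ\iota}$ has a pole on each component, has total degree at most $2(\delta+1)$, and satisfies $\varphi\circ\iota=\bar\varphi$.

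Compose $\varphi$ with the fold $w\mapsto\re w+i|\im w|$ of the Riemann sphere. The result is $\iota$-invariant, so it takes the same values on the two sides of each real component. It therefore defines a Lipschitz map $F:Z_f\to S^2\subset\R^3$. This map is holomorphic or antiholomorphic near almost every point, and its fibers have at most $4(\delta+1)$ points. In particular, $F_*\mu$ has no atoms.

Hersch's lemma \cite{Her,LY} states that a probability measure on $S^2$ without atoms can be moved by a M\"obius transformation $M$ to have barycenter $0$. Apply it to $F_*\mu$, and let $u_1,u_2,u_3$ be the coordinates of $M\circ F$. They have $\mu$-mean zero and $\sum u_j^2=1$. By conformality, $\sum\int|\nabla u_j|^2$ is twice the area of the image counted with multiplicity. This is at most $2\cdot4\pi\cdot4(\delta+1)$.
\end{proof}

\section{The probability of tameness}
The aim of this section is the following estimate.

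\begin{thm}\label{prob}
Assume \eqref{h0} and \eqref{h1}. For every $R>0$,
$$\Prob\{f_n\text{ is not $R$-tame}\}\leq\exp\big(Cn^3-n^2R/96\big)+Ad_ne^{-n^4}.$$
\end{thm}

Identify $\Pn$ with $\R^{d_n}$ through monomial coefficients, and let $\mathcal B=(-1,1)^{d_n}$. For $y\in\C^3$ define the real linear form $\ell_y(F)=\re F(y)$ on $\Pn$. Fix $1\leq m\leq d_n$. For $\mathbf y=(y_1,\dots,y_m)\in(\C^3)^m=\R^{6m}$ set
$$W(\mathbf y)=|\ell_{y_1}\wedge\dots\wedge\ell_{y_m}|^2,\qquad G(f,\mathbf y)=\prod_{i=1}^m|\nabla f(y_i)|^2,\qquad\Phi=W/G.$$
Thus $W$ is a Gram determinant. Both $W$ and $G$ are real polynomials in $(f,\mathbf y)$ of degree at most $2nm$. For nonsingular $f$ put
$$M_f=\{\mathbf y:\ |y_i|=1,\ f(y_i)=0\text{ for all }i\},\qquad\Lambda(f)=\max_{M_f}\sqrt{\Phi(f,\cdot)}.$$

The next lemma plays the role of \cite[Lemma 3.1]{Bay}. The point is that $\sqrt\Phi$ is dominated by the Jacobians of changes of variables that replace $m$ coefficients of $f$ by coordinates of the $y_i$. We control the multiplicity of these maps by B\'ezout's theorem, in the spirit of Yomdin's quantitative Sard theorem \cite{Yom}.

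\begin{lem}\label{moment}
For $1\leq m\leq d_n$ we have $\int_{\mathcal B}\Lambda(f)\,df\leq n^{Cn^2}$.
\end{lem}

\begin{proof}
Let $c_1,\dots,c_{3m}$ be the functions $\re f(y_i)$, $\im f(y_i)$ and $|y_i|^2-1$. For nonsingular $f$ their gradients in $\mathbf y$ are independent along $M_f$, because $\overline{\nabla f(y_i)}$ is nonzero and, by Euler's identity, orthogonal to $y_i$. So $M_f$ is a compact submanifold of $\R^{6m}$.

For almost every $\xi\in\R^{6m}$, the function $\Phi(f,\cdot)+\langle\xi,\cdot\rangle$ is Morse on $M_f$ \cite[Ch.~1, \S7]{GP}. By Fubini's theorem we can fix one $\xi$ with $|\xi|\leq m^{-1/2}$ for which this holds for almost every $f$. Note that $|\langle\xi,\mathbf y\rangle|\leq1$ on $M_f$.

The critical points are given by the Lagrange system
\begin{equation}\label{lagr}
c_1=\dots=c_{3m}=0,\qquad G^2\Big(\nabla_{\mathbf y}\Phi+\xi-\sum_j\lambda_j\nabla_{\mathbf y}c_j\Big)=0.
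\end{equation}
These are $9m$ polynomial equations of degree at most $6nm$ in $(f,\mathbf y,\lambda)\in\R^{d_n+9m}$. Let $\mathcal M$ be the set of solutions at which $f\in\mathcal B$, $G\neq0$, and the Jacobian matrix with respect to $(\mathbf y,\lambda)$ is invertible. It is a manifold of dimension $d_n$, and the coefficients of $f$ are local coordinates on it.

Every nondegenerate critical point with $f\in\mathcal B$ gives a point of $\mathcal M$. At a maximum of $\Phi+\langle\xi,\cdot\rangle$ on $M_f$ we have $\Phi\geq\Lambda^2-2$, so $\Lambda\leq\sqrt\Phi+2$. Hence
\begin{equation}\label{lift}
\int_{\mathcal B}\Lambda\,df\leq2^{d_n+1}+\int_{\mathcal M}\sqrt\Phi\,|df|,
\end{equation}
where $|df|$ is the pull-back of Lebesgue measure.

Locally on $\mathcal M$ the points $y_i$ are functions of $f$. Differentiating $\re f(y_i)=0$ in a direction $\dot f\in\Pn$ gives
$$\frac{\ell_{y_i}(\dot f)}{|\nabla f(y_i)|}=-\re\Big(\frac{\nabla f(y_i)}{|\nabla f(y_i)|}\cdot\dot y_i\Big).$$
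The right side is a combination, with coefficients in $[-1,1]$, of the differentials of the six real coordinates of $y_i$. Taking the wedge product over $i$, we get
$$\sqrt\Phi\leq\sum_{I,L}\Big|\det\frac{\partial\mathbf y_L}{\partial f_I}\Big|.$$
Here $L$ selects one real coordinate of each $y_i$, and $I$ selects $m$ coefficients of $f$. There are at most $6^m2^{d_n}$ terms.

The term indexed by $(I,L)$ is the absolute Jacobian of the map
$$(\mathbf y_L,f_{I^c}):\mathcal M\to[-1,1]^{d_n}.$$
Fix a value of this map. A preimage at which the Jacobian is nonzero is a nondegenerate solution of \eqref{lagr} in the remaining $9m$ unknowns. By B\'ezout's theorem there are at most $(6nm)^{9m}$ such preimages. The area formula now gives
$$\int_{\mathcal M}\sqrt\Phi\,|df|\leq6^m\,4^{d_n}(6nm)^{9m}\leq n^{Cn^2}.$$
Together with \eqref{lift}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prob}]
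Let $k=\lfloor n/4\rfloor$ and $m=\lceil d_k/3\rceil$, so that $n^2/96\leq m\leq d_n$. Suppose that $f\in\mathcal B$ is nonsingular and not $R$-tame. We construct $\mathbf y\in M_f$ one point at a time.

Let $j\leq m$, suppose that $y_1,\dots,y_{j-1}$ have been chosen, and let $V_j=\bigcap_{i<j}\ker\ell_{y_i}$. The requirement that $z_s^{n-k}Q\in V_j$ for $s=0,1,2$ imposes $3(j-1)<d_k$ linear conditions on $Q\in\mathcal P_k$. So it has a solution with $\|Q\|=1$. Since $f$ is not $R$-tame, there is a unit vector $y_j$ with
$$f(y_j)=0,\qquad|Q(y_j)|>e^R|\nabla f(y_j)|/\|f\|.$$
Choose $s$ so that the coordinate $z_s$ of $y_j$ has modulus at least $3^{-1/2}$, and put $F=z_s^{n-k}Q\in V_j$. After multiplying $y_j$ by a unimodular scalar, we may assume that $F(y_j)>0$. By \eqref{norms} we have $|F|_2\leq3^{k/2}$ and $\|f\|\leq d_n$. Hence
$$\big|\ell_{y_j}|_{V_j}\big|\geq\frac{F(y_j)}{|F|_2}\geq3^{-n/2}d_n^{-1}e^R\,|\nabla f(y_j)|.$$

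By Gram--Schmidt, $\sqrt{W(\mathbf y)}$ is the product of the left sides over $j$. Therefore $\Lambda(f)\geq e^{m(R-Cn)}$. Lemma \ref{moment} and Markov's inequality give
\begin{equation}\label{vol}
\mathrm{vol}\{f\in\mathcal B:\ f\text{ is not $R$-tame}\}\leq\exp\big(Cn^3-n^2R/96\big).
\end{equation}

It remains to pass to the law of $f_n$. By \eqref{h0} and \eqref{norms}, the linear map $a\mapsto\sum a_jS_j^n$ and its inverse have norm at most $e^{Cn}$. So, by \eqref{h1}, the density of $f_n$ on $\Pn$ is at most $e^{Cn^3}$. Outside an event of probability at most $Ad_ne^{-n^4}$ we have $|a_j|\leq e^n$ for all $j$, and then $f_n\in e^{Cn}\mathcal B$. Tameness is invariant under scaling, so replacing $\mathcal B$ by $e^{Cn}\mathcal B$ multiplies the volume in \eqref{vol} by at most $e^{Cn^3}$. The theorem follows.
\end{proof}

\section{A Poincar\'e inequality on tame curves}
We now show that a tame curve cannot be divided into two large parts by a function of small energy. Here $f$ may have complex coefficients.

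\begin{thm}\label{poin}
There are absolute constants $C,n_0$ with the following property. Let $f$ be $R$-tame of degree $n\geq n_0$, where $R\geq n$. Then there is an absolutely continuous probability measure $\mu$ on $Z_f$ such that
$$\Var_\mu(u)\leq\frac{CR}{n^2}\,\E(u)$$
for every real Lipschitz function $u$ on $Z_f$. If $\kappa(f)\leq e^R$, then $\mu$ can be chosen with $\mu\geq\frac1{2n}\omega|_{Z_f}$.
\end{thm}

We extend $u$ to a thin tube around the curve by a retraction, and harmonically to the rest of $X$. The energy of the extension is controlled by an identity of $\partial\bar\partial$-Bochner type, in the spirit of Siu \cite{Siu}. The polynomial $Q$ makes the tube thinner where the curve is nearly singular.

\begin{proof}
Write $Z=Z_f$ and assume that $\|f\|=1$. Let $Q$, of degree $k\leq n/4$, be as in Definition \ref{tame}. Put
$$\sigma=|Q|^2+\min_Z|\nabla f|^2>0,\qquad\psi=\log|f|-\log\sigma+3R,\qquad T=n\omega+dd^c\log\sigma.$$
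For a constant $\eta>0$, the function $\log(|Q(z)|^2+\eta|z|^{2k})$ is plurisubharmonic on $\C^3$. Hence $dd^c\log\sigma\geq-2k\omega$. The form $T$ is smooth, and
\begin{equation}\label{PL}
dd^c\psi=[Z]-T,\qquad T\geq\tfrac n2\,\omega.
\end{equation}
The geometry of the tube is described by the following lemma, which is proved at the end of the section.

\begin{lem}\label{tube}
For $n\geq n_0$ there are an open neighborhood $U$ of $Z$ and a smooth submersion $\rho:U\to Z$, equal to the identity on $Z$, with the following properties.
\begin{enumerate}
\item[(a)] Each fiber $\rho^{-1}(x)$ is an open subset of a projective line transverse to $Z$ at $x$.
\item[(b)] The set $\Theta=U\cap\{\psi\leq0\}$ is compact. On $S=U\cap\{\psi=0\}$ we have $d\psi\neq0$, and $\rho|_S$ is a submersion.
\item[(c)] Orient $S$ as the boundary of $\Theta$. Let $u$ be a smooth real function on $Z$, and put $v=u\circ\rho$ and $\alpha=du\wedge d^cu$. Then
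\begin{align*}
dv\wedge d^cv\wedge\omega&\leq2\,\rho^*\alpha\wedge\omega,&\rho^*\omega\wedge\omega&\leq2\,\omega^2&&\text{on }\Theta,\\
d^c\psi\wedge dv\wedge d^cv&\leq2\,d^c\psi\wedge\rho^*\alpha,&d^c\psi\wedge\rho^*\omega&\leq2\,d^c\psi\wedge\omega&&\text{on }S.
\end{align*}
\end{enumerate}
\end{lem}

By (a) and (b), $D_x=\Theta\cap\rho^{-1}(x)$ is a compact region with smooth boundary in a projective line. It meets $Z$ only at $x$, transversally. The form $d^c\psi$ is nonnegative on $\partial D_x$, and Stokes' theorem with \eqref{PL} gives
\begin{equation}\label{fiber}
\int_{\partial D_x}d^c\psi+\int_{D_x}T=1.
\end{equation}
In particular, $\int_{\partial D_x}d^c\psi\leq1$ and $\int_{D_x}\omega\leq2/n$.

Let $\Omega=X\setminus\Theta$. Its oriented boundary is $-S$, and $\psi$ is smooth on $\overline\Omega$. By \eqref{PL}, $\psi$ is superharmonic in $\Omega$. It vanishes on the boundary, so $\psi\geq0$ in $\Omega$.

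By approximation, it suffices to treat smooth $u$. Let $H[u]$ be the function that equals $u\circ\rho$ on $\Theta$ and solves the Dirichlet problem in $\Omega$ with these boundary values. It is smooth on $\overline\Omega$ and Lipschitz on $X$. Put $h=H[u]$ and $\beta=dh\wedge d^ch\geq0$.

\smallskip
\emph{Step 1: the energy of the extension.} Integrating (c) along the fibers of $\rho$ and using \eqref{fiber}, we get
\begin{equation}\label{inside}
\int_\Theta\beta\wedge\omega\leq\frac4n\,\E(u),\qquad\int_Sd^c\psi\wedge\beta\leq2\,\E(u).
\end{equation}
By \eqref{tang} and \eqref{bdry}, the second integral has the same value from either side of $S$.

In $\Omega$ we have $dd^c\beta=-dd^ch\wedge dd^ch$. Since $h$ is harmonic, the two eigenvalues of $dd^ch$ with respect to $\omega$ have sum zero. Their product is therefore nonpositive, so $dd^c\beta\geq0$. Formula \eqref{green} gives
$$\int_Sd^c\psi\wedge\beta=\int_\Omega\psi\,dd^c\beta+\int_\Omega T\wedge\beta\geq\frac n2\int_\Omega\beta\wedge\omega.$$
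Combining this with \eqref{inside}, we obtain
\begin{equation}\label{energy}
\int_X\beta\wedge\omega\leq\frac8n\,\E(u).
\end{equation}

\emph{Step 2: the measure $\mu$.} Let $\chi$ solve $dd^c\chi\wedge\omega=-\omega^2$ in $\Omega$, with $\chi=0$ on $S$. By \eqref{PL} and the maximum principle, $0\leq\chi\leq2\psi/n$. In particular, $d^c\chi\wedge\omega\geq0$ on $S$. For $\varphi$ smooth on $\overline\Omega$, formula \eqref{green} gives
\begin{equation}\label{torsion}
\int_\Omega\varphi\,\omega^2+\int_\Omega\chi\,dd^c\varphi\wedge\omega=\int_S\varphi\,d^c\chi\wedge\omega.
\end{equation}

Extend $\chi$ by zero to $\Theta$. Taking $\varphi\geq0$ in \eqref{torsion} shows that $dd^c\chi\wedge\omega\geq-\omega^2$ on $X$. We have $\psi\leq3R-2\log|Q|$, and the right side is nonnegative on $X$. Also $-\int_X\log|Q|\,\omega^2\leq Ck$ by \eqref{submean}. Hence $\int_X\chi\,\omega^2\leq CR/n$, and a second use of \eqref{submean} gives
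\begin{equation}\label{sup}
\sup_X\chi\leq CR/n.
\end{equation}

Define
$$\mu=\rho_*\big(\omega^2|_\Theta+(d^c\chi\wedge\omega)|_S\big).$$
This is a positive measure. It is absolutely continuous because $\rho$ and $\rho|_S$ are submersions. By \eqref{torsion}, every smooth function $w$ on $Z$ satisfies $\int_Zw\,d\mu=\int_XH[w]\,\omega^2$. In particular, $\mu$ has mass one.

\smallskip
\emph{Step 3: the variance.} Taking $w=u$ and $w=u^2$, we find
$$\Var_\mu(u)=\Var_{\omega^2}(h)+\int_X(H[u^2]-h^2)\,\omega^2.$$
The first term is at most $C\int_X\beta\wedge\omega$, by the Poincar\'e inequality on $X$. The function $\varphi=H[u^2]-h^2$ vanishes on $\Theta$ and satisfies $dd^c\varphi\wedge\omega=-2\beta\wedge\omega$ in $\Omega$. By \eqref{torsion}, the second term equals $2\int_\Omega\chi\,\beta\wedge\omega$. Now \eqref{sup} and \eqref{energy} give
$$\Var_\mu(u)\leq\frac{CR}n\int_X\beta\wedge\omega\leq\frac{CR}{n^2}\,\E(u).$$

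Finally, if $\kappa(f)\leq e^R$, take $Q=1$. Then $T=n\omega$, and $\chi=\psi/n$ in $\Omega$. The remaining two inequalities in (c), together with \eqref{fiber}, show that the density of $\mu$ with respect to $\omega|_Z$ at $x$ is at least
$$\frac12\int_{D_x}\omega+\frac1{2n}\int_{\partial D_x}d^c\psi=\frac1{2n}.$$
This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tube}]
All error terms below refer to $n\to\infty$ and are uniform in $f$, $Q$, $R\geq n$ and the point considered. For $x\in Z$ put
$$\gamma=|\nabla f|(x)\leq Cn,\qquad r=r(x)=n^{-4}\gamma.$$
Let $U$ be the union of the open balls $B(x,r(x))$. Since $|\nabla f|$ is $Cn^2$-Lipschitz, we have $r(x')=(1+o(1))r(x)$ for $x'\in Z\cap B(x,3r)$.

Fix $x\in Z$. Choose unitary coordinates in which $x=[1:0:0]$ and the polynomial $p(w)=f(1,w_1,w_2)$ satisfies $dp(0)=\gamma\,dw_2$. By \S\ref{cauchy},
\begin{equation}\label{flat}
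dp=\gamma\,\big(dw_2+O(n^{-2})\big)\qquad\text{for }|w|\leq5r.
\end{equation}
Use the rescaled variable $\zeta=w/r$. The holomorphic function $p/(\gamma r)$ tends to $\zeta_2$, and the Fubini--Study metric divided by $r^2$ tends to the Euclidean metric. Both limits hold with all derivatives on $|\zeta|\leq4$. Thus, in this ball and over $|\zeta_1|\leq3$, the curve $Z$ is a graph that tends smoothly to $\{\zeta_2=0\}$.

For $x'\in B(x,r)$, the points of $Z$ nearest to $x'$ lie on this graph. Along the graph, the squared distance from $x'$ has positive definite Hessian in $\zeta_1$. So there is a unique nearest point $\rho(x')$. By the implicit function theorem, $\rho$ is smooth and
\begin{equation}\label{proj}
d\rho=\mathrm{pr}+o(1)\quad\text{on }B(x,r),\qquad\text{where }\mathrm{pr}(w_1,w_2)=(w_1,0).
\end{equation}
The shortest geodesic from $\rho(x')$ to $x'$ is orthogonal to $Z$. A Fubini--Study geodesic stays in the projective line to which it is initially tangent. So each fiber of the submersion $\rho$ is a surface contained in a normal projective line, which proves (a).

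On $B(x,r)$, tameness gives $|Q|\leq e^R\gamma+Cnr\leq2e^R\gamma$. Therefore
$$\sigma\leq5e^{2R}\gamma^2,\qquad|d\sigma|\leq Cne^R\gamma.$$
Let $x'\in B(x,r)$ satisfy $\psi(x')\leq0$. Since $|p|=(1+|w|^2)^{n/2}|f|\leq2|f|$, at $x'$ we have
\begin{equation}\label{thin}
|p|\leq2e^{-3R}\sigma\leq10e^{-R}\gamma^2=o(\gamma r).
\end{equation}
So the distance from $x'$ to $Z$ is $o(r)$. It follows that $\Theta$ is the intersection of the closed set $\{\psi\leq0\}$ with the compact subset $\bigcup_{x\in Z}\overline B(x,r(x)/2)$ of $U$. Hence $\Theta$ is compact.

In our chart, $\psi=\log|p|-\frac n2\log(1+|w|^2)-\log\sigma+3R$. By \eqref{flat} and \eqref{thin}, at a point of $S\cap B(x,r)$,
$$2p\,\partial\psi=dp+O\big(e^{-3R}(n\sigma+|d\sigma|)\big)=\gamma\,\big(dw_2+o(1)\big).$$
Thus $d\psi\neq0$, and the complex tangent line $\ker\partial\psi$ makes an angle $o(1)$ with the $w_1$-axis. By \eqref{proj}, the restriction of $d\rho$ to this line is within $o(1)$ of a complex linear isometry. This completes (b). In view of \eqref{tang} and \eqref{bdry}, it also gives the two inequalities on $S$ in (c).

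On $\Theta$, \eqref{proj} gives $dv\wedge d^cv\wedge\omega=(1+o(1))\rho^*\alpha\wedge\omega$ and $\rho^*\omega\wedge\omega=(\frac12+o(1))\omega^2$. These imply the other two inequalities.
\end{proof}

\section{Maximal curves and the spectral gap}
We can now prove the results stated in the introduction.

\subsection{The upper bound}
Let $f\in\Pn$ be $R$-tame, with $R\geq n\geq n_0$. Apply Lemma \ref{hersch} to the measure $\mu$ of Theorem \ref{poin}. Summing the Poincar\'e inequalities for $u_1,u_2,u_3$ gives
\begin{equation}\label{key}
R\,(1+\delta(f))\geq c_0n^2
\end{equation}
for an absolute constant $c_0>0$.

\begin{proof}[Proof of the upper bounds in Theorem \ref{main}]
Put $R=c_0n^2/(2+2\delta)$, and let $C$ be the constant in Theorem \ref{prob}. If $\delta\leq cn$ with $c$ small, and $n$ is large, then $R\geq\max(1,192C)\,n$. By \eqref{key}, no polynomial with $\delta(f)\leq\delta$ is $R$-tame. Theorem \ref{prob} therefore gives
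$$\Prob\{\delta(f_n)\leq\delta\}\leq e^{-n^2R/192}+Ad_ne^{-n^4}.$$
This implies \eqref{def}. The case $\delta=0$ is the upper bound for maximal curves.
\end{proof}

\subsection{The lower bound}
We use the patchworking construction of Harnack's curves, as in Itenberg and Viro \cite{IV}. We need a patchworking parameter that does not depend on the degree, so we give a direct proof.

\begin{lem}\label{harnack}
There is a polynomial $H_n\in\Pn$ with coefficients in $[-1,1]$ such that every nonsingular $f\in\Pn$ with $|f-H_n|_2\leq e^{-Cn^2}$ is maximal.
\end{lem}

\begin{proof}
Let $t=10^{-4}$ and $\nu(i,j)=i^2+ij+j^2$. In affine coordinates, put
$$H_n(x,y)=\sum_{i,j\geq0,\ i+j\leq n}(-1)^{ij}\,t^{\nu(i,j)}x^iy^j.$$
There are $g_n$ lattice points $(p,q)$ with $p,q\geq1$ and $p+q<n$. For each of them substitute
$$x=(-1)^{q+1}t^{-2p-q}e^{\xi},\qquad y=(-1)^{p+1}t^{-p-2q}e^{\eta}.$$
Let $D_{pq}\subset\R^2$ be the closed topological disc given by $\max(|\xi|,|\eta|,|\xi-\eta|)\leq\log(4/t)$. The quotient of $H_n$ by its $(p,q)$ term is
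\begin{equation}\label{ratio}
\sum_{a,b}(-1)^{ab+a+b}\,t^{\nu(a,b)}e^{a\xi+b\eta},
\end{equation}
where $(p+a,q+b)$ runs over the exponents of $H_n$.

Put $s=\max(|a|,|b|,|a+b|)$. Each value $s\geq1$ is taken by $6s$ lattice vectors. Each such vector is a sum of $s$ of the vectors $\pm(1,0)$, $\pm(0,1)$, $\pm(1,-1)$, and it satisfies $\nu(a,b)\geq\frac34s^2$. So on $D_{pq}$ the terms of \eqref{ratio} with $s\geq2$ have total modulus at most
$$\sum_{s\geq2}6s\,t^{3s^2/4}(4/t)^s\leq\sum_{s\geq2}6s\,(4\sqrt t)^s<\tfrac1{10}.$$
The six terms with $s=1$ are all present and negative. At $\xi=\eta=0$ each equals $-t$, and at every point of $\partial D_{pq}$ one of them equals $-4$. Thus \eqref{ratio} exceeds $\frac12$ at the center of $D_{pq}$ and is less than $-\frac12$ on its boundary.

On $D_{pq}$ the $(p,q)$ term has constant sign and modulus at least $(t/4)^n$, while $|x|,|y|\leq4t^{-2n-1}$. If $C$ is large, then $f$ has the same signs as $H_n$ at the center and on the boundary. So the real locus of $f$ has a component in the interior of $D_{pq}$.

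These discs are pairwise disjoint. Indeed, if two indices differ modulo $2$, then the discs lie in different open quadrants. Otherwise the indices differ by some nonzero $(a,b)\in2\mathbb Z^2$. In logarithmic coordinates, the centers then differ by $\log(1/t)\,(2a+b,a+2b)$. Since
$$(2a+b)^2+(a+2b)^2+(a-b)^2=6\nu(a,b)\geq24,$$
their distance in the norm defining the discs is at least $\sqrt8\log(1/t)>2\log(4/t)$.

Finally, $H_n(0,0)=1$ and $H_n(-t^{-2},0)<-1$. So $f$ has a real zero on the axis $y=0$, which lies outside all the discs. Hence $b_0(f)\geq g_n+1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Maximality is invariant under scaling, and the map $a\mapsto\sum a_jS_j^n$ and its inverse have norm at most $e^{Cn}$. Rescale the ball in Lemma \ref{harnack} by a factor $e^{-C'n}$ with $C'$ large, and take its preimage under this map. The preimage lies in $[-1/A,1/A]^{d_n}$ and contains a cube of side $e^{-Cn^2}$. Almost every $a$ in that cube gives a maximal curve. By \eqref{h2}, the cube has probability at least $(A^{-1}e^{-Cn^2})^{d_n}\geq e^{-Cn^4}$, after increasing $C$.
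\end{proof}

\begin{rem}\label{cheb}
Under \eqref{h0} and \eqref{h2}, for every $\epsilon>0$ and all large $n$,
$$\Prob\{b_0(f_n)\geq(1-\epsilon)g_n\}\geq e^{-C_\epsilon n^3}.$$
This follows from the classical Chebyshev substitution. Fix $r\geq3$ with $2g_r/r^2>1-\epsilon$. Rescale the variables of $H_r$ so that its $g_r$ discs lie in $(-1,1)^2$. Let $T_l$ be the Chebyshev polynomial of degree $l=\lfloor n/r\rfloor$.

The polynomial $H_r(T_l(x),T_l(y))$ has degree at most $n$ and coefficients bounded by $e^{C_\epsilon n}$. The discs pull back to $l^2g_r\geq(1-\epsilon)g_n$ disjoint discs in $(-1,1)^2$. The signs at their centers and on their boundaries survive any change of the coefficients by at most $c_\epsilon/d_n$. The preceding proof now applies with a cube of side $e^{-C_\epsilon n}$.
\end{rem}

\subsection{The spectral gap}
\begin{proof}[Proof of Theorem \ref{gap}]
Every nonsingular $f$ is $R$-tame with $Q=1$ and $R=n+\log^+\kappa(f)$. So (1) follows from \eqref{key}.

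For (2), let $u$ have mean zero with respect to $\omega|_{Z_f}$. Let $\mu\geq\frac1{2n}\omega|_{Z_f}$ be the measure given by Theorem \ref{poin}. Then
$$\int_{Z_f}u^2\,\omega\leq\int_{Z_f}\Big(u-\int u\,d\mu\Big)^2\omega\leq2n\Var_\mu(u)\leq\frac{CR}n\,\E(u).$$
Hence $\lambda_1(Z_f)\geq cn/R$.

For (3), it suffices to show that $\kappa(f)\leq e^n$ with probability at least $1-e^{-n}$. Outside an event of probability at most $e^{-cn^4}$ we have $\|f\|\leq|a|\leq n^2$. Fix an $e^{-n}$-net of $X$ with at most $Ce^{4n}$ points. If $\|f\|\leq n^2$ and $\kappa(f)>e^n$, then by \S\ref{cauchy} we have $|\nabla f|\leq Cn^4e^{-n}$ at some point of the net.

At $[1:0:0]$ the three partial derivatives of $f$ are independent complex Gaussians of variance at least one. By unitary invariance, $\Prob\{|\nabla f|(x)\leq\epsilon\}\leq\epsilon^6$ for every $x\in X$. A union bound gives
$$\Prob\{\kappa(f)>e^n\}\leq e^{-cn^4}+Cn^{24}e^{-2n}\leq e^{-n}$$
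for large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An}
M.~Ancona.
\newblock Exponential rarefaction of maximal real algebraic hypersurfaces.
\newblock {\em J. Eur. Math. Soc.}, 26, 2024.

\bibitem{AG}
M.~Ancona and D.~Gayet.
\newblock Lower bound for the Cheeger constant of random complex curves.
\newblock arXiv preprint, 2024.

\bibitem{Bay}
T.~Bayraktar.
\newblock Equidistribution of zeros of random holomorphic sections.
\newblock {\em Indiana Univ. Math. J.}, 65:1759--1793, 2016.

\bibitem{BL}
T.~Bloom and N.~Levenberg.
\newblock Random polynomials and pluripotential-theoretic extremal functions.
\newblock {\em Potential Anal.}, 42:311--334, 2015.

\bibitem{Dem}
J.-P.~Demailly.
\newblock {\em Complex analytic and differential geometry}.
\newblock Online book, Institut Fourier, Grenoble.

\bibitem{DL}
D.~N.~Diatta and A.~Lerario.
\newblock Low-degree approximation of random polynomials.
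\newblock {\em Found. Comput. Math.}, 22:77--97, 2022.

\bibitem{GW}
D.~Gayet and J.-Y.~Welschinger.
\newblock Exponential rarefaction of real curves with many components.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 113:69--96, 2011.

\bibitem{GP}
V.~Guillemin and A.~Pollack.
\newblock {\em Differential topology}.
\newblock Prentice-Hall, 1974.

\bibitem{Har}
A.~Harnack.
\newblock \"Uber die Vieltheiligkeit der ebenen algebraischen Curven.
\newblock {\em Math. Ann.}, 10:189--198, 1876.

\bibitem{Her}
J.~Hersch.
\newblock Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A}, 270:1645--1648, 1970.

\bibitem{IV}
I.~Itenberg and O.~Viro.
\newblock Patchworking algebraic curves disproves the Ragsdale conjecture.
\newblock {\em Math. Intelligencer}, 18(4):19--28, 1996.

\bibitem{LL}
A.~Lerario and E.~Lundberg.
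\newblock Statistics on Hilbert's 16th problem.
\newblock {\em Int. Math. Res. Not.}, (12):4293--4321, 2015.

\bibitem{LY}
P.~Li and S.-T.~Yau.
\newblock A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces.
\newblock {\em Invent. Math.}, 69:269--291, 1982.

\bibitem{SZZ}
B.~Shiffman, S.~Zelditch, and S.~Zrebiec.
\newblock Overcrowding and hole probabilities for random zeros on complex manifolds.
\newblock {\em Indiana Univ. Math. J.}, 57:1977--1997, 2008.

\bibitem{Siu}
Y.-T.~Siu.
\newblock Complex-analyticity of harmonic maps, vanishing and Lefschetz theorems.
\newblock {\em J. Differential Geom.}, 17:55--138, 1982.

\bibitem{YY}
P.~C.~Yang and S.-T.~Yau.
\newblock Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds.
\newblock {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 7:55--63, 1980.

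\bibitem{Yom}
Y.~Yomdin.
\newblock The geometry of critical and near-critical values of differentiable mappings.
\newblock {\em Math. Ann.}, 264:495--515, 1983.

\end{thebibliography}
\end{document}
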